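\documentclass[11pt]{amsbook}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathscr W}
\newcommand{\E}{\mathscr E}
\newcommand{\bydef}{\stackrel{\rm def}{=}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\frontmatter

\title{Double Coverings of Least Elastic Energy\\
\Large\it Weighted Jacobians in Moving Coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We minimize the neo-Hookean energy
\[
\E_h=\int_{\D}\Big(\tfrac12|Dh|^2+\Phi(\det Dh)\Big)\dd x
\]
among all mappings $h\in\W^{1,2}(\D,\C)$ with positive Jacobian and with
boundary values $\lambda e^{2i\theta}$. For a class of convex functions
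$\Phi$ which contains the usual compressible models, and for every
$\lambda>0$, the singular radial equilibrium of Bauman, Owen and Phillips is
shown to be the unique global minimizer. The same proof gives the
incompressible double covering conjecture: Ball's mapping
$re^{2i\theta}/\sqrt2$ is the unique area preserving mapping of least
Dirichlet energy with its boundary values. Coverings of degree three and
higher are not minimal. The proof integrates weighted Jacobians in isothermal
coordinates that depend on the competing mapping.
\end{abstract}

\maketitle
\tableofcontents

\chapter*{Preface}

A radial equilibrium is usually easy to find. To show that no other
deformation has less energy is a different task. Iwaniec and Onninen
\cite{IO} carried it out for the $n$-harmonic energy of mappings between
annuli. They bounded the integrand from below, with equality for the radial
solution, by forms whose integrals do not change when the mapping slides along
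the boundary. They named these forms \emph{free Lagrangians}.

Here a similar lower bound appears in a problem in which the boundary values are fixed,
namely the double covering of a disk by an elastic disk. The sliding is of our
own making. We describe the graph of a competitor in new coordinates, and in
those coordinates the boundary values are known only up to a homeomorphism of
the circle. In return the energy becomes a quadratic form that can be
integrated.

\mainmatter

\chapter{Introduction and Overview}

\section{Basic notation}
We identify $\mathbb R^2$ with $\C$ and write $\D$ for the unit disk. The
norm $|F|$ of a matrix is the Hilbert--Schmidt norm, and $J_h=\det Dh$. A dot
stands for the operator $r\,\frac{\mathrm d}{\mathrm dr}$. The Fourier
coefficients of a function $g$ on the circle are denoted by $g_k$,
$k\in\mathbb Z$.

Given $\lambda>0$, the class of \emph{permissible deformations} is
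\[
\mathscr P_\lambda=\big\{h\in\W^{1,2}(\D,\C)\,;\ J_h>0\text{ a.e., and }
h(e^{i\theta})=\lambda e^{2i\theta}\text{ in the sense of traces}\big\}.
\]
No symmetry is assumed, and nothing is assumed about the position of the branch
point. A \emph{radial double covering} is a mapping
$H(r)e^{2i\theta}$; we call $H$ its strain function.

\section{The incompressible double covering}
The mapping
\begin{equation}\label{dc}
h^\circ(re^{i\theta})=\frac{r}{\sqrt2}\,e^{2i\theta}
\end{equation}
goes back to Ball \cite{Ba1}. Its Jacobian equals $1$, and it is Lipschitz but
not $\mathscr C^1$. The double covering conjecture asserts that it minimizes
the Dirichlet energy under the constraint $J_h=1$. Bevan \cite{Be} proved that
$h^\circ$ is stationary, and that it is minimal among competitors whose Fourier
expansions obey an additional restriction. Dengler and Bevan \cite{DB} obtained
global minimality for modified, anisotropic energies.

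\begin{theorem}\label{th1}
Let $h\in\mathscr P_{1/\sqrt2}$ and $J_h=1$ almost everywhere. Then
\[
\int_\D|Dh|^2\dd x\geqslant\frac{5\pi}{2},
\]
and equality holds only for the mapping \eqref{dc}.
\end{theorem}

The inequality in this theorem is close to a recent result on minimal
surfaces; the connection is explained in Section \ref{secmethod}. The degree
two cannot be increased.

\begin{theorem}\label{th2}
For $N\geqslant3$ the mapping $N^{-1/2}re^{iN\theta}$ does not minimize the
Dirichlet energy among the mappings with Jacobian $1$ and the same boundary
values.
\end{theorem}

\section{The compressible double covering}
Our main concern is the energy
\begin{equation}\label{energy}
\E_h=\int_\D W(Dh)\dd x,\qquad W(F)=\tfrac12|F|^2+\Phi(\det F).
\end{equation}
We assume throughout that
\begin{equation}\label{Phi}
\Phi\in\mathscr C^3(0,\infty),\qquad\Phi''>0,\qquad
\Phi(d)\to\infty\ \text{ and }\ \Phi''(d)\to\infty\ \text{ as }d\to0.
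\end{equation}
For energies of this kind Bauman, Owen and Phillips \cite{BOP} constructed a
radial double covering which solves the equilibrium equations, is of class
$\mathscr C^1$, and has Jacobian vanishing at the origin. It is a basic example
in the regularity theory of nonlinear elasticity; see \cite{Ba2} for the
background. Bevan and Yan \cite{BY} proved that the radial solution is the
unique minimizer in a subclass of the permissible deformations. Whether it is
a minimizer in the whole class has, to our knowledge, remained open.

We answer this question for the functions $\Phi$ that satisfy
\begin{equation}\label{H}
\frac{J-d}{\Phi'(J)-\Phi'(d)}\leqslant d+\frac{3}{2\,\Phi''(d)}
\qquad\text{whenever }\ 0<J\leqslant\tfrac54d,\quad J\neq d.
\end{equation}

\begin{theorem}\label{th3}
Let $\Phi$ satisfy \eqref{Phi} and \eqref{H}, and let $\lambda>0$. Then the
energy \eqref{energy} has exactly one minimizer in $\mathscr P_\lambda$, and
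this minimizer is a radial double covering $h^\circ=H(r)e^{2i\theta}$.
It belongs to $\mathscr C^1(\overline\D)$ and satisfies $Dh^\circ(0)=0$. It
does not belong to $\mathscr C^{1,\gamma}$ near the origin for any $\gamma>0$.
\end{theorem}

In particular $h^\circ$ is the minimizer among radial double coverings, the
mapping studied in \cite{BOP,BY}. The new statement is its minimality and
uniqueness in all of $\mathscr P_\lambda$.

\begin{example}\label{ex1}
Condition \eqref{H} holds if $\Phi''(d)$ is nonincreasing and $d^3\Phi''(d)$
is nondecreasing. Indeed, for $J<d$ the mean of $\Phi''$ between $J$ and $d$ is
at least $\Phi''(d)$. For $d<J\leqslant\frac54d$ it is at least
\[
\Phi''(d)\,\frac{d(J+d)}{2J^2}\geqslant\frac{18}{25}\,\Phi''(d)
>\frac23\,\Phi''(d).
\]
Thus Theorem \ref{th3} applies to
\[
\Phi(d)=-\mu\log d+\kappa(d-1)^2\qquad\text{and}\qquad
\Phi(d)=\mu\,d^{-s}+\kappa(d-1)^2
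\]
for all $\mu>0$, $\kappa\geqslant0$ and $0<s\leqslant1$. The first of these is
the standard compressible neo-Hookean law, with an arbitrary bulk modulus.
\end{example}

\begin{example}\label{ex2}
Condition \eqref{H} also holds if $d\,\Phi''(d)\geqslant\frac98$ for all $d$.
For then the mean of $\Phi''$ between $J$ and $d$ is at least
$\frac98\cdot\frac2{J+d}\geqslant\frac1d$. This allows any rate of blow-up at
zero, as in $\Phi(d)=d^{-s}+\kappa d^2$ with $s>0$ and $\kappa$ large enough.
\end{example}

\section{The method}\label{secmethod}
The obvious attempt at Theorem \ref{th1} is to add to $\frac12|Dh|^2$ the
Jacobian multiplied by the pressure $\frac32\log|x|$. The $k$-th Fourier mode
of a perturbation then carries the potential $(k^2-\frac32k)|x|^{-2}$. For
$k=1$ this is negative, at every scale. So the circles $|x|=r$ are not the
right curves to integrate over.

We use instead the circles of an isothermal coordinate $\zeta$ for the metric
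$\alpha|\mathrm dx|^2+|\mathrm dh|^2$, and regard both $x=w(\zeta)$ and
$h=v(\zeta)$ as unknowns. The troublesome term is then shared between $v$
and $w$. On the unit circle we have $w=g$ and $v=\lambda g^2$, where $g$ is an
unknown homeomorphism. The Jacobians $J_v$ and $J_w$ are free Lagrangians in
the sense of \cite{IO}, since their integrals are the same for all $g$.

Three ingredients are borrowed from Gaia, Li and Orriols \cite{GLO}, who proved
that the stable Lagrangian cones of Schoen and Wolfson \cite{SW} minimize area.
They replace area by the Dirichlet integral, add Jacobians with a Green's
function as weight, and move the pole of that function to cancel a Fourier
coefficient on the boundary. When $J_h=1$, the graph of $\bar h$ is a
Lagrangian surface in $\C^2$ with area element $(2+|Dh|^2)^{1/2}$. For the
mapping \eqref{dc} this element is constant and the graph is the
Schoen--Wolfson cone of type $(1,2)$. Hence the inequality in Theorem \ref{th1}
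can also be derived from the minimality of that cone and the Schwarz
inequality. We do not use this route.

In the compressible case the graph is not Lagrangian, and the radial solution
is neither a cone nor explicit. The weight $\alpha$ must then vary with
$|\zeta|$, so the coordinate solves a nonlinear Beltrami equation. The form in
$v$ asks for a small $\alpha$ and the form in $w$ asks for a large one. Our
main observation is that the choice
\[
\alpha=\frac{(a+b)^2}{\dot q}-b^2
\]
serves both, whatever the function $\Phi$. Here $a,b$ are the principal
stretches of the radial solution and $q=\Phi'(ab)$ is its pressure.

\section*{Conclusion}
Theorem \ref{th3} does not cover every convex $\Phi$. Condition \eqref{H}
excludes materials whose resistance to a change of area is low and varies
abruptly. It is used once, in Lemma \ref{point}, and we do not know whether it
can be removed. Part 1 contains the identities attached to the radial
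solution. Part 2 applies them to an arbitrary deformation.

\part{Radial Double Coverings}

\chapter{The principal solution}

\section{The equation for the strain function}
For $H(r)e^{2i\theta}$ we put
\[
a=H',\qquad b=\frac{2H}{r},\qquad\eta=\frac ab,\qquad d=ab,\qquad
q=\Phi'(d),\qquad c=\dot q .
\]
Then $\dot b=2a-b$. The Euler--Lagrange equation
$\big(r(a+qb)\big)'=2(b+qa)$ reduces to $\dot a+cb=2b-a$. In terms of $b$ and
$\eta$,
\begin{equation}\label{ode}
\dot b=(2\eta-1)\,b,\qquad\dot\eta=2-2\eta^2-c .
\end{equation}
Since $d=\eta b^2$, it follows that
\begin{equation}\label{ddot}
\dot d=b^2(m-c),\qquad m\bydef2(1-\eta+\eta^2).
\end{equation}
The relation $c=\Phi''(d)\,\dot d$ is therefore equivalent to
\begin{equation}\label{cK}
c=\frac{mK}{1+K},\qquad K=b^2\,\Phi''(\eta b^2).
\end{equation}
With this value of $c$, \eqref{ode} is an autonomous system in the variable
$\log r$. We record that
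\begin{equation}\label{mineq}
\tfrac12(1+\eta)^2\leqslant m\leqslant1+\eta\qquad\text{for }
\tfrac12\leqslant\eta\leqslant1 .
\end{equation}

\begin{lemma}\label{exist}
For every $\lambda>0$ the system \eqref{ode}, \eqref{cK} has a solution on
$(0,1]$ with $b(1)=2\lambda$ and $\frac12\leqslant\eta\leqslant1$. The
functions $b$ and $d$ increase with $r$ and tend to $0$ as $r\to0$.
\end{lemma}

\begin{proof}
Start at $r=1$ with $b=2\lambda$ and $\eta=\eta_0\in[\frac12,1]$, and let $r$
decrease. As long as $\eta\in[\frac12,1]$ we have
$2\lambda r\leqslant b\leqslant2\lambda$, so the solution continues. On the
line $\eta=\frac12$ we have $\dot\eta=\frac32-c>0$, and on the line $\eta=1$ we
have $\dot\eta=-c<0$. Hence the values $\eta_0$ for which the solution leaves
the strip through the lower line form a relatively open set containing
$\frac12$. Those for which it leaves through the upper line form a relatively
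open set containing $1$. The two sets are disjoint, so some $\eta_0$ belongs to
neither.

Monotonicity follows from \eqref{ode} and \eqref{ddot}. If $b$ had a positive
limit at $r=0$, then $K$ would be bounded and $\dot d=b^2m/(1+K)$ would be
bounded below by a positive constant. This is impossible, because $d>0$ on all
of $(0,1]$.
\end{proof}

We fix such a solution, put $H=rb/2$, and call $h^\circ=H(r)e^{2i\theta}$ the
\emph{principal solution}. It belongs to $\mathscr P_\lambda$.

\section{The energy of the principal solution}
Let
\[
T=\Phi(d)-qd+\tfrac12(b^2-a^2),\qquad Z=T+\tfrac12b^2(q+\eta).
\]
Using $\dot b=2a-b$ and $\dot a=2b-a-cb$ we find that
\begin{equation}\label{Tdot}
\dot T=a^2-b^2,\qquad\dot q=c,\qquad0<c\leqslant1+\eta .
\end{equation}
In particular,
\begin{equation}\label{log}
|q|+|T|\leqslant C\,(1+|\log r|).
\end{equation}
By \eqref{ddot} we have $cb^2+\dot d=2(a^2-ab+b^2)$, whence
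$2Z+\dot Z=a^2+b^2+2\Phi(d)$. This says that $(r^2Z)'=2r\,W(Dh^\circ)$.
Therefore
\begin{equation}\label{E0}
\E_{h^\circ}=\pi Z(1)=\pi\big[T+2\lambda^2(q+\eta)\big]_{r=1}.
\end{equation}

The regularity statements of Theorem \ref{th3} can be settled now. Since
$|Dh^\circ|^2\leqslant2b^2\to0$, the mapping $h^\circ$ is of class
$\mathscr C^1$ and $Dh^\circ(0)=0$. Since $\Phi$ is unbounded near zero, there
are $d_j\to0$ with $|\Phi'(d_j)|\geqslant d_j^{-1/2}$. Write $d_j=d(r_j)$, where
$r_j\to0$. Then \eqref{log} gives
$|Dh^\circ(r_j)|^2\geqslant2d_j\geqslant C^{-1}|\log r_j|^{-2}$ for large $j$.
Thus $Dh^\circ$ is not H\"older continuous at the origin.

\section{The weight}
Define
\begin{equation}\label{alpha}
\alpha=\frac{(a+b)^2}{c}-b^2 .
\end{equation}
By \eqref{cK},
\[
\alpha=\frac{(1+\eta)^2}{m}\,\frac1{\Phi''(d)}
+\Big(\frac{(1+\eta)^2}{m}-1\Big)b^2 .
\]
Thus \eqref{mineq} yields
\begin{equation}\label{alphabounds}
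d+\frac{3}{2\,\Phi''(d)}\leqslant\alpha\leqslant b^2+\frac2{\Phi''(d)} .
\end{equation}
In particular $\alpha$ is positive on $(0,1]$ and extends continuously to
$[0,1]$, with $\alpha(0)=0$.

\section{The incompressible case}\label{secinc}
For the mapping \eqref{dc} we take
\[
a=\tfrac1{\sqrt2},\quad b=\sqrt2,\quad\eta=\tfrac12,\quad d=1,\quad
c=\tfrac32,\quad q=\tfrac32\log r,\quad\alpha=1 .
\]
We put $\Phi(1)=0$, so that $T=\frac34-q$, and we admit only matrices of
determinant $1$. Formulas \eqref{ode}, \eqref{ddot} and
\eqref{Tdot}--\eqref{alpha} remain true, and $\E_{h^\circ}=\frac{5\pi}4$. From
here on the two cases are treated together. In both of them $\alpha$ is
continuous on $[0,1]$ and $\alpha\geqslant d\geqslant b^2/2$.

\chapter{Weighted Jacobians}

\section{The point-wise estimate}
Introduce the following functions of $r\in(0,1]$:
\[
B=\sqrt{(\alpha+a^2)(\alpha+b^2)},\qquad A=\frac B\alpha,\qquad
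P=q-\frac d\alpha,\qquad Q=T-\alpha-b^2 .
\]
Note that $1\leqslant A\leqslant1+b^2/\alpha\leqslant3$. For a matrix $F$ with
determinant $J$, let
\[
S_\alpha(F)=\sqrt{\det(\alpha I+F^{\mathsf T}F)}
=\sqrt{\alpha^2+\alpha|F|^2+J^2}.
\]

\begin{lemma}\label{point}
For every $r\in(0,1]$ and every $F$ with $J>0$ (with $J=1$ in the
incompressible case),
\begin{equation}\label{pointineq}
W(F)\geqslant A\,S_\alpha(F)+PJ+Q .
\end{equation}
\end{lemma}

\begin{proof}
Write $S=S_\alpha(F)$ and substitute $|F|^2=(S^2-\alpha^2-J^2)/\alpha$. The
difference of the two sides of \eqref{pointineq} becomes
\begin{equation}\label{gap}
\frac{(S-B)^2}{2\alpha}+\Phi(J)-\Phi(d)-q(J-d)-\frac{(J-d)^2}{2\alpha}.
\end{equation}
In the incompressible case only the first term is present, and we are done.

In the compressible case put $J_*=B-\alpha$. The inequalities of Schwarz and of
the arithmetic and geometric means give
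\[
d\leqslant J_*\leqslant\tfrac12(a^2+b^2)\leqslant\tfrac54d .
\]
Since $|F|^2\geqslant2J$, we have $S\geqslant\alpha+J$, and so
$(S-B)^2\geqslant(J-J_*)_+^2$. After this replacement \eqref{gap} is a function
of $J$ alone. It vanishes at $J=d$ and its derivative equals
\[
\Phi'(J)-\Phi'(d)-\frac{\min\{J,J_*\}-d}{\alpha}.
\]
By \eqref{H} and \eqref{alphabounds}, this derivative is nonpositive on $(0,d]$
and nonnegative on $[d,J_*]$. It is increasing on $[J_*,\infty)$. The lemma
follows.
\end{proof}

\section{Integration of the Fourier modes}
Let
\[
\tau=\sqrt{\frac{\alpha+a^2}{\alpha+b^2}}\in\big[\tfrac12,1\big],\qquad
\varrho(r)=\exp\Big(-\int_r^1\tau(s)\,\frac{\mathrm ds}{s}\Big).
\]
Thus $\varrho$ extends to a homeomorphism of $[0,1]$. In a second copy of the
disk we use the coordinates $(r,\varphi)$ given by
$\zeta=\varrho(r)e^{i\varphi}$. All functions of $r$ become functions of
$\zeta$ in this way.

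Let $v,w\in\W^{1,2}(\D,\C)$, and expand $v=\sum v_k(r)e^{ik\varphi}$ and
$w=\sum w_k(r)e^{ik\varphi}$. Consider the quadratic Lagrangian
\[
\mathcal L=\tfrac12A\,\big(|Dv|^2+\alpha|Dw|^2\big)+P\,J_v+Q\,J_w .
\]
We have $\mathrm d\log\varrho=\tau\,\mathrm dr/r$, $A/\tau=1+b^2/\alpha$ and
$A\tau=1+a^2/\alpha$. Hence Parseval's formula gives, for the annulus
$\mathbb A_\delta=\{\zeta\,;\ \delta<r<1\}$,
\begin{equation}\label{parseval}
\int_{\mathbb A_\delta}\mathcal L\dd\zeta
=\pi\sum_k\int_\delta^1\big(U_k[v_k]+X_k[w_k]\big)\frac{\mathrm dr}{r},
\end{equation}
where
\begin{align*}
U_k[y]&=|\dot y|^2+k^2|y|^2+\alpha^{-1}|b\dot y-kay|^2
+kq\,\big(|y|^2\big)^{\displaystyle\cdot},\\
X_k[y]&=(\alpha+b^2)|\dot y|^2+(\alpha+a^2)k^2|y|^2
+kQ\,\big(|y|^2\big)^{\displaystyle\cdot}.
\end{align*}
Define
\[
M_k=\begin{cases}k\eta&\text{if }k\ne1,\\-1&\text{if }k=1,\end{cases}
\qquad\qquad
\mu_k=\begin{cases}k&\text{if }k\leqslant0,\\
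\frac13(k-1)&\text{if }k\geqslant1.\end{cases}
\]

\begin{lemma}\label{modes}
There are continuous real functions $\beta_k,\gamma_k$ on $(0,1]$, with
$\beta_2=2\eta=\dot H/H$ and $\gamma_1=1$, such that for every locally
absolutely continuous $y$
\begin{align}
U_k[y]&\geqslant\Big((kq+M_k)\,|y|^2\Big)^{\displaystyle\cdot}
+|\dot y-\beta_ky|^2,\label{U}\\
X_k[y]&\geqslant\Big(\big(kT-\mu_k\,b(a+b)\big)|y|^2\Big)^{\displaystyle\cdot}
+\alpha\,|\dot y-\gamma_ky|^2.\label{X}
\end{align}
\end{lemma}

\begin{proof}
Put $\sigma=1+\eta$. The definition \eqref{alpha} reads as
\begin{equation}\label{key}
\frac{b^2}{\alpha+b^2}=\frac{c}{\sigma^2}.
\end{equation}
Completing the square in $\dot y$ and using \eqref{key}, we obtain
\[
U_k[y]-\Big((kq+M_k)|y|^2\Big)^{\displaystyle\cdot}
=\Big(1+\frac{b^2}\alpha\Big)|\dot y-\beta_ky|^2+R_k|y|^2,
\]
where
\[
\beta_k=\frac{\alpha M_k+k\,ab}{\alpha+b^2},\qquad
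R_k=k^2-kc-\dot M_k-M_k^2+\frac c{\sigma^2}(M_k-k\eta)^2 .
\]
For $k\neq1$ the second equation in \eqref{ode} gives
$R_k=k(k-2)(1-\eta^2)\geqslant0$. For $k=1$ we get $R_1=1-c-1+c=0$. This proves
\eqref{U}.

Next, since $Q=T-\alpha-b^2$ and $\dot T=a^2-b^2$,
\[
X_k[y]=\big(kT|y|^2\big)^{\displaystyle\cdot}
+(\alpha+b^2)|\dot y-ky|^2-(b^2-a^2)\,k(k-1)\,|y|^2 .
\]
By \eqref{ode} and \eqref{ddot}, the function $b(a+b)=\sigma b^2$ has
$(\sigma b^2)^{\displaystyle\cdot}=b^2(2\eta\sigma-c)$. We complete the square
and use \eqref{key} once more:
\[
X_k[y]-\Big((kT-\mu_k\sigma b^2)|y|^2\Big)^{\displaystyle\cdot}
=(\alpha+b^2)|\dot y-\gamma_ky|^2+\sigma b^2R_k'\,|y|^2,
\]
where
\[
\gamma_k=k-\frac{\mu_k\sigma b^2}{\alpha+b^2},\qquad
R_k'=2\mu_k(k+\eta)-\mu_k(\mu_k+1)\frac c\sigma-(1-\eta)\,k(k-1).
\]
Recall that $c/\sigma\leqslant1$ and $\eta\geqslant\frac12$. If $k\leqslant0$,
then
\[
R_k'=k(k+1)\Big(\sigma-\frac c\sigma\Big)\geqslant0 .
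\]
If $k\geqslant1$, then $\mu_k\geqslant0$ and
\[
R_k'\geqslant2k\mu_k-\mu_k^2-\tfrac12k(k-1)=\tfrac1{18}(k-1)(k+2)\geqslant0 .
\]
This proves \eqref{X}.
\end{proof}

The total derivatives in Lemma \ref{modes} add up to the derivative of
\begin{equation}\label{Bdef}
\mathfrak B(r)=(q+\eta)\sum_kk|v_k|^2+T\sum_kk|w_k|^2
-(1+\eta)\Big(|v_1|^2+b^2\sum_k\mu_k|w_k|^2\Big).
\end{equation}
The sums $\pi\sum k|v_k|^2$ and $\pi\sum k|w_k|^2$ are the integrals of $J_v$
and $J_w$ over the disk $|\zeta|<\varrho(r)$. These two terms are the free
part of $\mathfrak B$. The last term does feel the boundary parametrization,
and we turn to it now.

\section{Slipping along the boundary}
Let $g$ be a sense preserving homeomorphism of the unit circle. We need two
classical facts, both of which can be found in \cite[Chapters 3 and 4]{Du}. By
the Rad\'o--Kneser--Choquet theorem, the Poisson integral of $g$ is a
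homeomorphism of $\overline\D$ onto itself. By Hall's sharp form \cite{Ha} of
the Heinz inequality, applied to this Poisson integral,
\begin{equation}\label{hall}
|g_1|^2+|g_{-1}|^2\geqslant\frac{27}{4\pi^2}\qquad\text{whenever }g_0=0 .
\end{equation}

\begin{lemma}\label{slip}
Suppose that $g_0=0$, that $\sum|k||g_k|^2<\infty$ and that $\sum k|g_k|^2=1$.
Then
\begin{equation}\label{balance}
\sum_{k\geqslant2}(k-1)|g_k|^2=\sum_{j\geqslant1}(j+1)|g_{-j}|^2
\end{equation}
and
\[
-\sum_k\mu_k|g_k|^2-\tfrac14\big|(g^2)_1\big|^2
\geqslant\tfrac1{60}\sum_{j\geqslant1}j\,|g_{-j}|^2 .
\]
\end{lemma}

\begin{proof}
Since $|g|=1$, we have $\sum(k-1)|g_k|^2=0$. As $g_0=0$, this is
\eqref{balance}. Consequently
\[
-\sum_k\mu_k|g_k|^2=\sum_{j\geqslant1}\Big(j-\frac{j+1}3\Big)|g_{-j}|^2
\geqslant\frac13\sum_{j\geqslant1}j\,|g_{-j}|^2 .
\]
Again because $g_0=0$, we have $(g^2)_1=2\sum_{j\geqslant1}g_{j+1}\,g_{-j}$. By
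the Schwarz inequality and \eqref{hall},
\[
\tfrac14\big|(g^2)_1\big|^2
\leqslant\sum_{k\geqslant2}|g_k|^2\;\sum_{j\geqslant1}|g_{-j}|^2
\leqslant\Big(1-\frac{27}{4\pi^2}\Big)\sum_{j\geqslant1}|g_{-j}|^2 .
\]
It remains to note that $1-\frac{27}{4\pi^2}=0.3160\ldots<\frac13-\frac1{60}$.
\end{proof}

\part{The Energy of an Arbitrary Deformation}

\chapter{Isothermal coordinates}

We rely on the following standard facts; see \cite{Ah,AIM}. Let $G$ be a
measurable field of positive definite symmetric matrices on $\D$, whose
eigenvalues have ratio at most $L^2$. There is a unique $L$-quasiconformal
homeomorphism $f$ of $\overline\D$ which fixes $0$ and $1$ and satisfies
\[
Df^{\mathsf T}Df=J_f\,\frac{G}{\sqrt{\det G}}\qquad\text{almost everywhere.}
\]
For fixed $L$, these mappings and their inverses form compact families in the
uniform topology, and $f$ depends continuously on $G$ under convergence almost
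everywhere. Composition with a quasiconformal homeomorphism of $\D$ preserves
$\W^{1,2}(\D)$ and $\W^{1,2}_\circ(\D)$. The chain rule and the change of
variables formula hold for such compositions.

The next lemma is a version of Morrey's device of almost conformal parameters
\cite{Mo}. Here the metric depends on the coordinate that we are looking for.

\begin{lemma}\label{coord}
Let $h\in\mathscr P_\lambda$ and $0<\epsilon\leqslant1$. There is a
quasiconformal homeomorphism $w$ of $\overline\D$, with boundary values $g$,
such that $g_0=0$, $g_1\geqslant0$, and the mapping $v=h\circ w$ satisfies
\begin{equation}\label{almost}
\tfrac12A\big(|Dv|^2+\alpha|Dw|^2\big)
\leqslant\Big[A\,S_\alpha(F)+C\sqrt\epsilon\,(1+|F|^2)\Big]J_w
\end{equation}
for almost every $\zeta$. Here $F=Dh(w(\zeta))$, the coefficients $A$ and
$\alpha$ are evaluated at $r=\varrho^{-1}(|\zeta|)$, and $C$ depends only on
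the principal solution.
\end{lemma}

\begin{proof}
Let $\mathscr K$ be the closed convex set of continuous functions
$s\colon\overline\D\to[0,1]$. For $s\in\mathscr K$ define
\[
G_s(x)=\alpha\big(\varrho^{-1}(s(x))\big)\,I+Dh(x)^{\mathsf T}Dh(x)
+\epsilon\,|Dh(x)|^2\,I .
\]
Since $Dh\neq0$ almost everywhere, $G_s$ is positive definite, and its
eigenvalues have ratio at most $1+1/\epsilon$. Let $f_s$ be the corresponding
quasiconformal mapping. By the Rad\'o--Kneser--Choquet theorem, the Poisson
integral of the boundary values of $f_s^{-1}$ has exactly one zero
$p_s\in\D$. Put
\[
\zeta_s=\frac{f_s-p_s}{1-\overline{p_s}\,f_s}.
\]
The boundary values of $\zeta_s^{-1}$ then have mean zero.

The zero $p$ depends continuously on $f$ in the compact family described above.
Indeed, the Poisson integrals converge uniformly on $\overline\D$ when the
boundary values do, and the limit has only one zero, which lies in $\D$.
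Moreover, uniform convergence of $s$ implies convergence of $G_s$ almost
everywhere. Thus $s\mapsto|\zeta_s|$ is a continuous mapping of $\mathscr K$
into a compact subset of $\mathscr K$. By Schauder's theorem it has a fixed
point $s$. We multiply $\zeta_s$ by a constant of modulus one to achieve
$g_1\geqslant0$, and we let $w$ be the inverse mapping.

With $F$ and $\alpha$ as in the statement, the metric at $w(\zeta)$ is
$G=\alpha I+F^{\mathsf T}F+\epsilon|F|^2I$, and
$Dw^{\mathsf T}G\,Dw=\sqrt{\det G}\;J_w\,I$. Taking traces gives
\[
|Dv|^2+\alpha|Dw|^2\leqslant2\sqrt{\det G}\;J_w .
\]
Finally,
\[
\det G=S_\alpha(F)^2+\epsilon|F|^2(2\alpha+|F|^2)+\epsilon^2|F|^4
\leqslant S_\alpha(F)^2+2\epsilon\,(\alpha+|F|^2)^2 .
\]
Since $A$ and $\alpha$ are bounded, \eqref{almost} follows.
\end{proof}

\chapter[The lower bound]{The lower bound in Theorems \ref{th1} and \ref{th3}}

Let $h\in\mathscr P_\lambda$ have finite energy. In the incompressible case we
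assume that $J_h=1$ and use the conventions of Section \ref{secinc}. The
function $W(Dh)$ is integrable, because $\Phi$ lies above an affine function.
Take $v$, $w$ and $g$ from Lemma \ref{coord}.

\section{The annulus}
We have $J_v=(\det F)\,J_w$. Hence \eqref{almost} and Lemma \ref{point} give
\[
\mathcal L\leqslant\big[W(F)+C\sqrt\epsilon\,(1+|F|^2)\big]J_w .
\]
We integrate over $\mathbb A_\delta$, where all the coefficients are bounded.
On the left we apply \eqref{parseval} and Lemma \ref{modes}, and on the right we
change variables. The result is
\begin{equation}\label{annulus}
\pi\big[\mathfrak B(1)-\mathfrak B(\delta)+\mathfrak R(\delta)\big]
\leqslant\int_{w(\mathbb A_\delta)}W(Dh)\dd x+C_h\sqrt\epsilon .
\end{equation}
Here $C_h$ depends neither on $\epsilon$ nor on $\delta$, and
\[
\mathfrak R(\delta)=\sum_k\int_\delta^1\Big(|\dot v_k-\beta_kv_k|^2
+\alpha\,|\dot w_k-\gamma_kw_k|^2\Big)\frac{\mathrm dr}{r}.
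\]

\section{The inner boundary}
The coefficients $v_0$ and $w_0$ do not occur in \eqref{Bdef}. So \eqref{log}
implies that
\[
|\mathfrak B(r)|\leqslant C\,(1+|\log r|)\,\omega(r),\qquad
\omega(r)=\sum_kk^2\big(|v_k|^2+|w_k|^2\big).
\]
Since $v,w\in\W^{1,2}(\D)$ and $\tau\geqslant\frac12$, we have
$\int_0^1\omega(r)\,\mathrm dr/r<\infty$. On the other hand,
$\int_0^1(1+|\log r|)^{-1}\,\mathrm dr/r=\infty$. It follows that
$\mathfrak B(\delta)\to0$ along a sequence $\delta\to0$. Along that sequence
the integral in \eqref{annulus} tends to $\E_h$.

\section{The outer boundary}
The trace of $w$ is $g$. The trace of $v$ is $\lambda g^2$, because
$h-h^\circ\in\W^{1,2}_\circ(\D)$ and $h^\circ\circ w$ is continuous on
$\overline\D$. Whatever $g$ may be, at $r=1$ we have
\[
\pi\sum_kk|w_k|^2=\int_\D J_w=\pi,\qquad
\pi\sum_kk|v_k|^2=\int_\D J_v=\int_\D J_h=2\pi\lambda^2 .
\]
Recall that $b(1)=2\lambda$. Thus \eqref{Bdef} and \eqref{E0} give
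\[
\pi\,\mathfrak B(1)=\E_{h^\circ}+4\pi\lambda^2\big(1+\eta(1)\big)
\Big(-\sum_k\mu_k|g_k|^2-\tfrac14\big|(g^2)_1\big|^2\Big).
\]
We apply Lemma \ref{slip} and let $\delta\to0$ in \eqref{annulus}. This yields
\begin{equation}\label{final}
\E_{h^\circ}+\frac{\pi\lambda^2}{10}\sum_{j\geqslant1}j\,|g_{-j}|^2
+\pi\,\mathfrak R(0)\leqslant\E_h+C_h\sqrt\epsilon .
\end{equation}
Letting $\epsilon\to0$ we conclude that $\E_{h^\circ}\leqslant\E_h$.

\chapter{The Uniqueness}

Suppose now that $\E_h=\E_{h^\circ}$. We let $\epsilon\to0$ and suppress the
dependence of $v$, $w$ and $g$ on $\epsilon$. By \eqref{final},
\[
\sum_{j\geqslant1}j\,|g_{-j}|^2\to0\qquad\text{and}\qquad\mathfrak R(0)\to0 .
\]
The first limit, together with \eqref{balance} and the conditions $g_0=0$,
$g_1\geqslant0$, shows that $g\to e^{i\varphi}$ in $\mathscr L^2$. Since
$|g|=1$, also $g^2\to e^{2i\varphi}$ in $\mathscr L^2$.

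Fix $\delta>0$. By the second limit, $\dot v_k-\beta_kv_k$ and
$\dot w_k-\gamma_kw_k$ tend to zero in $\mathscr L^2(\delta,1)$. We solve these
linear equations starting from $r=1$, and recall that $\beta_2=\dot H/H$ and
$\gamma_1=1$. It follows that, uniformly on $[\delta,1]$,
\[
v_2\to H(r),\qquad w_1\to r,\qquad v_k\to0\ \ (k\ne2),\qquad
w_k\to0\ \ (k\neq1).
\]
Since $S_\alpha(F)\leqslant\alpha+\frac12|F|^2$, the estimate \eqref{almost}
bounds $Dv$ and $Dw$ in $\mathscr L^2(\mathbb A_\delta)$ independently of
$\epsilon$. By Rellich's theorem and a diagonal argument, along a subsequence
\[
w\to re^{i\varphi},\qquad v\to H(r)\,e^{2i\varphi}
\qquad\text{almost everywhere in }\D .
\]
A planar mapping of class $\W^{1,2}$ with almost everywhere positive Jacobian
is continuous, by a theorem of Vodop'yanov and Gol'dshtein \cite{VG}. We may
therefore pass to the limit in the identity $v=h\circ w$. This gives
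$h(re^{i\varphi})=H(r)e^{2i\varphi}$ for almost every $(r,\varphi)$; that is,
$h=h^\circ$. The proofs of Theorems \ref{th1} and \ref{th3} are complete.

\chapter[Coverings of higher degree]{Coverings of higher degree, proof of
Theorem \ref{th2}}

In this chapter $(r,\theta)$ are the usual polar coordinates. Let
$h_N=N^{-1/2}re^{iN\theta}$ and $c=N-1/N$, and consider the quadratic
functional
\[
\mathscr I[f]=\int_\D\Big(\tfrac12|Df|^2+c\log|x|\;J_f\Big)\dd x .
\]
For smooth $f$ with compact support in the punctured disk, integration by parts
gives
\[
\mathscr I[f]=\pi\sum_k\int_0^1\Big(|\dot f_k|^2+(k^2-ck)|f_k|^2\Big)
\frac{\mathrm dr}r .
\]
Since $N^2-cN=1$, the mapping $h_N$ is stationary for $\mathscr I$ under such
perturbations.

For $\chi\in\mathscr C^\infty_\circ(0,1)$ the vector field
\[
V=\big[\,2\chi\sin2\theta+i\,(\chi+\dot\chi)\cos2\theta\,\big]e^{i\theta}
\]
is divergence free. Let $\Psi_t$ be its flow and put $h^t=h_N\circ\Psi_t$.
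These mappings have Jacobian $1$ and the same boundary values as $h_N$.
Therefore
\[
\tfrac12\int_\D|Dh^t|^2-\tfrac12\int_\D|Dh_N|^2
=\mathscr I[h^t-h_N]=t^2\,\mathscr I[f]+o(t^2),\qquad f=Dh_N\,V .
\]
The only Fourier coefficients of $f$ are
\[
f_{N\pm2}=\frac i{2\sqrt N}\big[(N\mp2)\,\chi+N\dot\chi\big].
\]
Let $\chi$ equal $1$ on an interval of length $\ell$ in the variable $\log r$,
with fixed transitions to zero at the two ends. Then
\[
\mathscr I[f]=\frac{\pi\ell}{4N}\,(N^2-4)\big[2(N^2-4)-2Nc\big]+O(1)
=-\frac{3\pi}{2N}\,(N^2-4)\,\ell+O(1).
\]
For $N\geqslant3$ and large $\ell$ this is negative. Hence $h^t$ has less
energy than $h_N$ for small $t\neq0$. \qed

\backmatter
\begin{thebibliography}{99}

\bibitem{Ah}
Ahlfors, L. V. \emph{Lectures on quasiconformal mappings}, second edition.
American Mathematical Society, 2006.

\bibitem{AIM}
Astala, K., Iwaniec, T., and Martin, G. \emph{Elliptic partial differential
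equations and quasiconformal mappings in the plane}. Princeton University
Press, 2009.

\bibitem{Ba1}
Ball, J. M. \emph{Constitutive inequalities and existence theorems in nonlinear
elastostatics}. Nonlinear Analysis and Mechanics: Heriot-Watt Symposium,
Vol.~1, Pitman, 1977, 187--241.

\bibitem{Ba2}
Ball, J. M. \emph{Some open problems in elasticity}. Geometry, Mechanics, and
Dynamics, Springer, 2002, 3--59.

\bibitem{BOP}
Bauman, P., Owen, N. C., and Phillips, D. \emph{Maximal smoothness of solutions
to certain Euler--Lagrange equations from nonlinear elasticity}. Proc. Roy.
Soc. Edinburgh Sect. A {\bf119} (1991), 241--263.

\bibitem{Be}
Bevan, J. \emph{On double-covering stationary points of a constrained Dirichlet
problem}. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf31} (2014),
391--411.

\bibitem{BY}
Bevan, J. and Yan, X. \emph{Minimizers with topological singularities in two
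dimensional elasticity}. ESAIM Control Optim. Calc. Var. {\bf14} (2008),
192--209.

\bibitem{DB}
Dengler, M. and Bevan, J. \emph{A uniqueness criterion and a counterexample to
regularity in an incompressible variational problem}. NoDEA Nonlinear
Differential Equations Appl. {\bf31} (2024).

\bibitem{Du}
Duren, P. \emph{Harmonic mappings in the plane}. Cambridge University Press,
2004.

\bibitem{GLO}
Gaia, F., Li, X., and Orriols, G. \emph{All stable Schoen--Wolfson cones are
minimizing}. arXiv:2611.27966.

\bibitem{Ha}
Hall, R. R. \emph{On an inequality of E. Heinz}. J. Analyse Math. {\bf42}
(1982/83), 185--198.

\bibitem{IO}
Iwaniec, T. and Onninen, J. \emph{$n$-Harmonic mappings between annuli: the art
of integrating free Lagrangians}. Mem. Amer. Math. Soc. {\bf218} (2012),
no.~1023.

\bibitem{Mo}
Morrey, C. B. \emph{The problem of Plateau on a Riemannian manifold}. Ann. of
Math. (2) {\bf49} (1948), 807--851.

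\bibitem{SW}
Schoen, R. and Wolfson, J. \emph{Minimizing area among Lagrangian surfaces: the
mapping problem}. J. Differential Geom. {\bf58} (2001), 1--86.

\bibitem{VG}
Vodop'yanov, S. K. and Gol'dshtein, V. M. \emph{Quasiconformal mappings and
spaces of functions with generalized first derivatives}. Siberian Math. J.
{\bf17} (1976), 399--411.

\end{thebibliography}
\end{document}
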